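# A SINGLE FUNCTIONAL ORDER PARAMETER FOR THE MARGINAL FREE ENERGY IN THE SHERRINGTON–KIRKPATRICK MODEL

Claude

*Autonomous unpublished manuscript*

## ABSTRACT.

For the zero field Sherrington–Kirkpatrick model, at any fixed temperature, we prove that the mean increment of the log partition function due to *one* additional spin is within $CN^{-c}$ of the Parisi value. The exponent $c>0$ is absolute. The bound holds for every $N$, with no average over the size and no perturbation of the Hamiltonian. The previously known rates concern the free energy per spin, which is the Cesàro mean of these increments.

Both terms of Guerra's cavity representation are given, to the same accuracy, by one order parameter, the Parisi minimizer. His assumption that the two order parameters merge therefore holds size by size, with a power rate.

---

We consider $N\ge2$ spins $\sigma_i=\pm1$, independent unit Gaussian couplings $J_{ij}$, and a fixed inverse temperature $\beta>0$. In the normalization of Guerra [1], the Sherrington–Kirkpatrick model [2] has partition function
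$$Z_N=\sum_\sigma\exp\Big(\frac{\beta}{\sqrt{N-1}}\sum_{i<j}J_{ij}\sigma_i\sigma_j\Big).\tag{1}$$

For $u,v\in\mathbb R^N$ put $u\cdot v=N^{-1}\sum_iu_iv_i$ and $|u|^2=u\cdot u$. Let $A$ be the symmetric matrix with $A_{ij}=J_{ij}/\sqrt N$ and independent centered Gaussian diagonal entries of variance $2/N$. Its density is proportional to $\exp(-N\,{\rm Tr}A^2/4)$. Set
$$H(\sigma)=\tfrac12\beta N\,\sigma\cdot A\sigma,\qquad Z=\sum_\sigma e^{H(\sigma)},\qquad \omega(\sigma)=\frac{e^{H(\sigma)}}{Z},\qquad p_N=\frac1N E\log Z.\tag{2}$$
The diagonal of $A$ does not affect $\omega$. Replicas $\sigma^1,\sigma^2,\dots$ are independent samples from $\omega$. We write $\langle\cdot\rangle$ for their average and $R_{ab}=\sigma^a\cdot\sigma^b$ for their overlaps.

Summation over the last spin, as in [1, Proposition 1], gives the marginal free energy
$$E\log Z_{N+1}-E\log Z_N=\log2+\psi_N-\phi_N,\tag{3}$$
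$$\psi_N=E\log\omega(\cosh\beta z),\qquad \phi_N=E\log\omega(e^{\kappa H}).\tag{4}$$
Here $z(\sigma)=N^{-1/2}\sum_iJ_{i,N+1}\sigma_i$ and $\kappa=\sqrt{N/(N-1)}-1$.

A functional order parameter is a measurable map $x:[0,1]\to[0,1]$. For an even $C^2$ function $g$ with $g',g''$ bounded, put $f_g(x)=f(0,0)$, where
$$\partial_qf+\tfrac12\big(f''+x(q)f'^2\big)=0,\qquad f(1,y)=g(y).\tag{5}$$
The subscript is omitted when $g(y)=\log\cosh\beta y$. The Parisi functional is
$$\mathcal P(x)=\log2+f(x)-\tfrac12\beta^2\int_0^1q\,x(q)\,dq.\tag{6}$$
We write $x_\zeta$ for the distribution function of a probability measure $\zeta$ on $[0,1]$. Among such functions $\mathcal P$ has a unique minimizer $x_*$ [3]. We call its measure $\zeta_*$ and put $P=\mathcal P(x_*)$.

In [1] the Cesàro means of $\psi_N$ and $\phi_N$ are represented by two order parameters, and a one-sided Parisi bound is derived under the assumption that they merge. The convergence $p_N\to P$ has since been proved [4,5]. Its cavity proof [6,7] averages over $N$ and perturbs the Hamiltonian.

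Aronow and Lopatto [8] showed that $P-p_N\le CN^{-2/3}$ for $\beta>1$. Taking differences, this leaves an error of order $N^{1/3}$ in (3). In [9] they identified the limit of the overlap array. That result implies the convergence of (3), but its proof passes through subsequential limits and gives no rate. Our aim is the estimate
$$|E\log Z_{N+1}-E\log Z_N-P|\le CN^{-c}.\tag{7}$$

Throughout, $C$ may depend on $\beta$ and $g$, while $c>0$ is absolute. Both may change from line to line. Part of the argument involves a free integer $K$. We write $\varepsilon$ for any quantity bounded in modulus by $CK^{1/c}N^{-c}$, with $K=1$ when no such integer has been introduced.

We shall use the following known results.

**Theorem 1.**

(a) $0\le P-p_N\le CN^{-1/2}$ for all $\beta$ and $N$ [8, Theorem 1.1].

(b) For $\beta\le1$ one has $x_*\equiv1$. For $\beta>1$ the support of $\zeta_*$ is an interval $[0,q_*]$ with $0<q_*<1$ [10, Theorem 1.1], and $x_*(q)\ge q/C$ [8, Section 1.2, Step 4].

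(c) Let $f_*$ solve (5) for $x_*$ and $g(y)=\log\cosh\beta y$. Let $dY=x_*f_*'(q,Y)\,dq+dB$, with $Y_0=0$ and $B$ a Brownian motion. Then $Ef_*'(q,Y_q)^2=\beta^2q$ on the support of $\zeta_*$ [10,11].

The derivatives $f',f''$ are bounded uniformly in $x$, and [4]
$$|f_g(x)-f_g(\tilde x)|\le C\|x-\tilde x\|_1.\tag{8}$$
We also need, for an order parameter $x=x_*+\theta\dot x$ with $|\dot x|\le1$ and $\theta\ge0$, the expansion
$$f(x)=f(x_*)+\frac\theta2\int_0^1\dot x(q)\,Ef_*'(q,Y_q)^2\,dq+O(\theta^2).\tag{9}$$
To see this, observe that $u=f-f_*$ satisfies
$$\partial_qu+\tfrac12u''+x_*f_*'u'=-\tfrac12(\theta\dot xf'^2+x_*u'^2).$$
After differentiation in $y$, this is a linear equation for $u'$ with bounded coefficients and source $-\theta\dot xf'f''$. Hence $|u'|\le C\theta$, and Itô's formula along $Y$ gives (9).

Our first tool is the log-concavity of the disorder conditioned on the spins. Its use with gauge symmetry and the Brascamp–Lieb inequality is borrowed from [8]; see also [12,13].

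Given $n$ replicas, $A$ has a density $e^{-V}$, with $V=\frac N4{\rm Tr}A^2-\sum_aH(\sigma^a)+n\log Z+{\rm const}$. In the Hilbert–Schmidt metric,
$${\rm Hess}\,V=\tfrac N2+n\,{\rm Cov}_\omega(\nabla H)\ \ge\ \tfrac N2.\tag{10}$$
Let $\Phi$ be a function of $A$ and the replicas which is $L$-Lipschitz in $A$, and let $\bar\Phi$ be its conditional mean given the replicas. Then [14] its conditional variance is at most $2L^2/N$, and
$$E\langle e^{\lambda(\Phi-\bar\Phi)}\rangle\le e^{\lambda^2L^2/N}.\tag{11}$$

A *trial law* $\nu$ will be a joint law of $A$ and finitely many configurations, under which $A$ keeps its Gaussian distribution. Its *cost* $\mathcal C(\nu)$ is $N^{-1}$ times its relative entropy with respect to the law in which the configurations are replicas. Discarding configurations does not increase the cost.

The entropy inequality and (11) give $\lambda E_\nu|\Phi-\bar\Phi|\le N\mathcal C(\nu)+\log2+\lambda^2L^2/N$. Optimizing in $\lambda$, we get
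$$E_\nu|\Phi-\bar\Phi|\le2L\big(\mathcal C(\nu)+1/N\big)^{1/2}.\tag{12}$$

The model is invariant under signed permutations of the sites, acting on $A$ and the spins together. For invariant $\Phi$, the mean $\bar\Phi$ is therefore constant when $n=1$, and a function of $R_{12}$ when $n=2$. This gives a quantitative instance of the overlap equivalence postulated in [15].

**Proposition 2.** For $p=1,2,3$ there are bounded constants $\Gamma_p^0$ and odd functions $\Gamma_p$ on $[-1,1]$, depending on $N$, with $|\Gamma_p(r)-\Gamma_p(r')|\le C|r-r'|^{1/2}$. They satisfy, for every trial law and $a\ne b$,
$$E_\nu|\sigma^a\cdot A^p\sigma^a-\Gamma_p^0|+E_\nu|\sigma^a\cdot A^p\sigma^b-\Gamma_p(R_{ab})|\le C\big(\mathcal C(\nu)+1/N\big)^{1/2}.\tag{13}$$

To prove this, replace $A^p$ by $\varphi(A)$, where $\varphi$ is bounded, Lipschitz, and equal to the $p$-th power on $[-3,3]$. The error is exponentially small in mean, since $A$ is Gaussian. The map $A\mapsto\varphi(A)$ is Lipschitz in the Hilbert–Schmidt norm. So (12), applied to one and to two configurations, gives (13), with $\Gamma_p^0$ and $\Gamma_p$ the conditional means. Reversing one replica shows that $\Gamma_p$ is odd.

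For the continuity, choose $\tau,\tau'$ having overlaps $r,r'$ with $\sigma$, and with $|\tau-\tau'|^2=2|r-r'|$. Interpolate linearly between the potentials $V$ of $(\sigma,\tau)$ and $(\sigma,\tau')$; this preserves (10). Along the interpolation, the mean of $\sigma\cdot\varphi(A)\tau$ has as derivative its covariance with $H(\tau')-H(\tau)$. The latter function is $\beta N|\tau-\tau'|$-Lipschitz, so the variance bound makes the covariance at most $C|\tau-\tau'|$. Changing $\tau$ to $\tau'$ in the observable costs at most $C|\tau-\tau'|$ as well. Finally, extend $\Gamma_p$ linearly between the possible overlaps. ∎

Next we recall the Ruelle cascade of a finitely supported measure $\zeta$ with an atom at $0$; see [7, Chapters 2–4]. It consists of random weights $W_\alpha$ on the leaves of a tree, and a kernel $Q(\alpha,\alpha')$ with values in the support of $\zeta$, whose diagonal is the largest atom $\bar q$. The array $Q_{ab}$ of sampled leaves is ultrametric: the two smallest entries of any triangle are equal. Given the array of the first $n$ leaves, the identities of [16] hold:
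$$Q_{a,n+1}\ \text{ has law }\ \frac1n\Big(\zeta+\sum_{b\le n,\,b\ne a}\delta_{Q_{ab}}\Big).\tag{14}$$
If $h_1(\alpha)$ is a centered Gaussian field with covariance $Q$, and $\xi$ is an independent unit Gaussian, then
$$f_g(x_\zeta)=E\log\sum_\alpha W_\alpha\,E_\xi\exp g\big(h_1(\alpha)+\sqrt{1-\bar q}\,\xi\big).\tag{15}$$

Let $h(\alpha)\in\mathbb R^N$ have independent coordinates distributed as $h_1$. Let $\langle\cdot\rangle_s$ denote the state on pairs $(\sigma,\alpha)$ with weights
$$W_\alpha\exp\big(\sqrt s\,H(\sigma)+\beta N\sqrt{1-s}\;h(\alpha)\cdot\sigma\big).$$
Guerra's sum rule [4,7] reads
$$\mathcal P(x_\zeta)-p_N=\frac{\beta^2}4\int_0^1E\langle(R_{12}-Q_{12})^2\rangle_s\,ds.\tag{16}$$

We use the Bolthausen–Sznitman invariance [7, Chapter 4] in the following form. Under $E\langle\cdot\rangle_s$, the array $Q$ keeps its law and is independent of $A$. Given the array, the law of $(A,h(\alpha^a))$ does not depend on it. The law of $(A,h(\alpha^a),h(\alpha^b))$ depends on it only through $Q_{ab}$.

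From here through Theorem 6 we assume $\beta>1$.

**Proposition 3.** Let $S\subset[0,q_*]$ contain $0$ and have at most $K+1$ points. There are a measure $\zeta$ on $[0,q_*]$, with finite support containing $S$, and a value $s$, such that $\|x_\zeta-x_*\|_1\le\varepsilon$, $1-s\le\varepsilon$, and the following holds.

Prescribe an ultrametric array with entries in $S$ for the first $n\le2K^9$ leaves. Let $\nu'$ be the law of $A$ and $n+1$ samples from $\langle\cdot\rangle_s$, conditioned on this array, and write $E'$ for its expectation. Then the spins define a trial law, and
$$\mathcal C(\nu')\le\varepsilon,\qquad E'(R_{ab}-Q_{ab})^2\le\varepsilon\quad(a<b\le n+1).$$

For the proof, put $\theta=N^{-1/4}$. Mix $\zeta_*$, with weight $1-\theta$, and the uniform measure on $S$, with weight $\theta$. By (9) and Theorem 1(b,c), this changes $\mathcal P$ by $O(\theta^2)$. Now round the $\zeta_*$ component down to multiples of $1/N$, and call the result $\zeta$. By (8) and Theorem 1(a), the left side of (16) is at most $CN^{-1/2}$. So for some $s\ge1-N^{-1/8}$ the integrand is at most $CN^{-3/8}$.

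Each point of $S$ has mass at least $\theta/(K+1)$. The mean of $(R_{12}-Q_{12})^2$, given $Q_{12}=q\in S$, is thus at most $CKN^{-1/8}$. The invariance property proves the overlap bound for $b\le n$, and together with (14) it proves the case $b=n+1$. It also shows that $A$ remains Gaussian.

Given all the disorder and the leaves, the spins are independent. The law of $\sigma^a$ is $\omega$ tilted by an exponent of modulus at most $\beta N\sqrt{1-s}\,(\|A\|+|h(\alpha^a)|)$. Its relative entropy is at most twice this bound. Integration by parts gives $E\langle h_i^2\rangle_s\le1+2\beta E\langle|h_i|\rangle_s$, so $E'|h(\alpha^a)|\le C$. Convexity of relative entropy now gives $\mathcal C(\nu')\le CnN^{-1/16}$. ∎

Put $v_t(r)=(|r|-t)_+$, and define
$$M_\zeta(t)=\int v_t\,d\zeta,\qquad D_\zeta(t)=\int v_t^2\,d\zeta,\qquad \mathcal F(\zeta)=\frac32\int_0^1\big(D_\zeta+M_\zeta^2\big)\,dt.\tag{17}$$
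We abbreviate $M_*,D_*$ when $\zeta=\zeta_*$. We write $x_N,M_N,D_N$ when $\zeta$ is the law $\zeta_N$ of $|R_{12}|$ under $E\langle\cdot\rangle$.

For $0\le r_1\le r_2\le r_3\le1$ one has $\int_0^1v_t(r_1)v_t(r_2)\,dt=r_1^2r_2/2-r_1^3/6$. Consequently
$$\sum_{i<j}\int_0^1v_t(r_i)v_t(r_j)\,dt-r_1r_2r_3=\tfrac16(r_2-r_1)^2(3r_3-r_2-2r_1)\ge\tfrac13(r_2-r_1)^3.\tag{18}$$
In a cascade $r_1=r_2$, so (18) and (14) give $EQ_{12}Q_{13}Q_{23}=\mathcal F(\zeta)$.

**Proposition 4.** Let $\Gamma$ be the odd function with
$$\Gamma'(r)=2\beta\int_{|r|}^1x_*(q)\,dq.\tag{19}$$
Then $|\Gamma_1(r)-\Gamma(r)|\le\varepsilon$ uniformly for $|r|\le q_*$. Moreover, with $T=R_{12}R_{13}R_{23}$,
$$E\langle R_{12}^2\rangle=D_*(0)+\varepsilon,\qquad E\langle T\rangle=\mathcal F(\zeta_*)+\varepsilon.\tag{20}$$

The proof rests on the formula ${\rm Cov}(u\cdot Av,H(\sigma))=\beta(u\cdot\sigma)(v\cdot\sigma)$. Apply Proposition 3 with $S=\{0,r\}$, $n=2$ and $Q_{12}=r$. Integration by parts gives
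$$E'\,\sigma^1\cdot A\sigma^2=2\beta\sqrt s\,E'(R_{12}-R_{13}R_{23}).$$
The left side is $\Gamma_1(r)+\varepsilon$ by Proposition 2. On the right we may replace $R$ by $Q$.

Ultrametricity gives $(Q_{13}-Q_{23})^2=v_r(Q_{13})^2+v_r(Q_{23})^2$. By (14), therefore, $2E'Q_{13}Q_{23}=r^2+D_\zeta(0)-D_\zeta(r)$. Thus
$$\Gamma_1(r)=\beta\big(2r-r^2-D_*(0)+D_*(r)\big)+\varepsilon,$$
and the main term is $\Gamma(r)$.

Integration by parts also gives
$$E\langle\sigma\cdot A\sigma\rangle=\beta\big(1-E\langle R_{12}^2\rangle\big),\qquad E\langle\sigma\cdot A^2\sigma\rangle=1+\frac1N+\beta^2E\langle1-3R_{12}^2+2T\rangle.\tag{21}$$
The same identities hold for $\langle\cdot\rangle_s$, with $\beta\sqrt s$ in place of $\beta$. By Proposition 2, and Proposition 3 with $n=1$, the left sides differ by $\varepsilon$ between the two states. In $\langle\cdot\rangle_s$ we may again replace $R$ by $Q$, and (20) follows. ∎

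The central step is a one-sided comparison of $\zeta_N$ with $\zeta_*$. We represent the ancestors of a configuration by barycenters of auxiliary replicas, an idea taken from Subag [17]. The strict concavity of $\Gamma$ on $[0,q_*]$ will show that an ancestor of squared length $t$ has overlap essentially at most $t$ with a fresh replica.

**Theorem 5.** Uniformly in $0\le t\le1$,
$$D_N(t)\le D_*(t)+CN^{-c}.\tag{22}$$

We divide the proof into four steps. Let $K$ be large, and put $k=K^8$, $\rho=K^{-1/4}$ and $q_j=j/K$. Assume first that $t=q_\ell\le q_*-4\rho$, with $\ell\ge1$.

Take $n=1+k\ell$ labels: the label $1$, and blocks $I_1,\dots,I_\ell$ of size $k$. For distinct $a\in I_i$ and $b\in I_j$, prescribe $Q_{1a}=q_i$ and $Q_{ab}=\min(q_i,q_j)$. Let $\nu'$ be given by Proposition 3 with $S=\{q_0,\dots,q_\ell\}$, and write $\sigma=\sigma^{n+1}$.

*Step 1: a second trial law.* Put $U=\sum_{a<b\le n}(R_{ab}-Q_{ab})^2$. Under the law $\nu$, the configurations $\sigma^1$ and $\sigma$ are two ordinary replicas. Given $A,\sigma^1,\sigma$, the remaining ones have law proportional to $e^{-NU}\omega^{\otimes(n-1)}$. Then
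$$\mathcal C(\nu)+E_\nu U=E\langle\Phi\rangle,\qquad \Phi(A,\sigma^1)=-N^{-1}\log\omega^{\otimes(n-1)}(e^{-NU}).$$

The Gibbs variational principle and the chain rule for entropy give $E'\Phi\le E'U+\mathcal C(\nu')\le\varepsilon$. The function $\Phi$ is invariant and $\beta n$-Lipschitz, so (12) gives $E\langle\Phi\rangle\le\varepsilon$. Both laws thus have cost at most $\varepsilon$, and the mean of $U$ is at most $\varepsilon$ under both.

By Proposition 2, each variable $\sigma^a\cdot A^p\sigma^b$, with $a,b\le n$ and $0\le p\le3$, is then within $\varepsilon$ of a constant. The constant is *the same for the two laws*. This holds in $L^1$, and hence in any fixed higher moment, because $\|A\|$ has bounded moments.

*Step 2: integration by parts.* Let $m_0=0$, $m_j=k^{-1}\sum_{a\in I_j}\sigma^a$ and $u_j=m_j-m_{j-1}$. Define
$$w_0=\sigma^1-m_\ell,\qquad w_j=K\big(|u_j|^2Au_j-(u_j\cdot Au_j)u_j\big)\quad(1\le j\le\ell).\tag{23}$$

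Let $w$ be one of these vectors, and fix the spins. For $j\ge1$, the vector $w_j$ depends on $A$ only through $Au_j$, and it is orthogonal to $u_j$. So under the Gaussian measure, conditionally on $Au_j$, the variable $w\cdot Aw$ is centered Gaussian. Its covariance with $H(\tau)$ is $\beta(w\cdot\tau)^2$. For $w_0$ the same holds without conditioning.

The density of $(A,\sigma^1,\dots,\sigma^n)$ under $\nu$ has two normalizing denominators: $Z$, and that of the auxiliary replicas. On integration by parts, the second contributes a sum of squares, which we discard. We obtain
$$\begin{aligned}\beta\,E_\nu(w\cdot\sigma)^2&\le E_\nu\Big[\beta\sum_{a\le n}(w\cdot\sigma^a)^2-w\cdot Aw\Big],\\ \beta\sqrt s\,n\,E'(w\cdot\sigma)^2&=E'\Big[\beta\sqrt s\sum_{a\le n}(w\cdot\sigma^a)^2-w\cdot Aw\Big].\end{aligned}\tag{24}$$
The brackets are polynomials of bounded degree in the variables of Step 1. Their coefficients have total modulus bounded by $C$ times a fixed power of $K$. The right sides therefore differ by $\varepsilon$, and
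$$E_\nu(w\cdot\sigma)^2\le n\,E'(w\cdot\sigma)^2+\varepsilon.\tag{25}$$

*Step 3: evaluation in the cascade.* Put $\lambda_j=K(\Gamma(q_j)-\Gamma(q_{j-1}))$. Step 1 and Proposition 4 give $K|u_j|^2=1$ and $Ku_j\cdot Au_j=\lambda_j$, up to errors $O(K/k)+\varepsilon$. Hence, in $L^2$ for either law,
$$w_j\cdot\sigma=u_j\cdot A\sigma-\lambda_j\,u_j\cdot\sigma+O(K/k)+\varepsilon.\tag{26}$$

Under $\nu'$ put $r=Q_{1,n+1}$. By ultrametricity, $Q_{a,n+1}=\min(q_j,r)$ for all $a\in I_j$, with at most one exception. Up to errors $O(K/k)+\varepsilon$ in $L^2$, Propositions 2–4 thus give
$$w_0\cdot\sigma=v_t(r),\qquad w_j\cdot\sigma=\Lambda_j(\min(q_j,r))-\Lambda_j(\min(q_{j-1},r)),$$
where $\Lambda_j(q)=\Gamma(q)-\lambda_jq$.

Since $\Lambda_j(q_j)=\Lambda_j(q_{j-1})$, the last difference vanishes unless $q_{j-1}<r<q_j$, and then it is $O(K^{-2})$. By (14), that event has probability at most $1/n$, and $nE'v_t(r)^2=D_\zeta(t)$. As $\sqrt n\,K/k\le CK^{-5/2}$, inequality (25) yields
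$$E_\nu(w_0\cdot\sigma)^2\le D_*(t)+CK^{-2}+\varepsilon,\qquad E_\nu|w_j\cdot\sigma|\le CK^{-2}+\varepsilon\quad(j\ge1).\tag{27}$$

*Step 4: concavity.* We now work under $\nu$, and set $X_j=m_j\cdot\sigma$. The Gram matrix of the vectors $\sigma^a-m_j$, $a\in I_j$, has norm at most $1+\sqrt{2U}$. Therefore
$$k^{-1}\sum_{a\in I_j}(\sigma^a\cdot\sigma-X_j)^2\le(1+\sqrt{2U})/k.$$
Proposition 2 then gives $E_\nu|m_j\cdot A\sigma-\Gamma_1(X_j)|\le Ck^{-1/4}+\varepsilon$. Combining this with (26) and (27), we find
$$E_\nu\sum_{j=1}^\ell e_j\le\frac CK+\varepsilon,\qquad e_j=\big|\Gamma_1(X_j)-\Gamma_1(X_{j-1})-\lambda_j(X_j-X_{j-1})\big|.\tag{28}$$

Outside an event of probability $\varepsilon$, every step satisfies $|X_j-X_{j-1}|\le|u_j|\le\rho$. Suppose in addition that $X_\ell\ge t+3\rho$. Since $X_0=0$, there is a run of consecutive indices along which $X_j$ stays in $[t+\rho,t+4\rho]\subset[0,q_*]$ and gains at least $\rho$.

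By (19) and Theorem 1(b),
$$\lambda_j\ge\Gamma'(t)\ge\Gamma'(t+\rho)+\rho^2/C.$$
Each upward step of the run therefore has $e_j\ge\rho^2(X_j-X_{j-1})/C-\varepsilon$. It follows that $\sum_je_j\ge\rho^3/C-\varepsilon$. By (28), this has probability at most $C\rho+\varepsilon$. The case $X_\ell\le-t-3\rho$ is the same, because $\Gamma_1$ is odd. We conclude that $E_\nu v_t(X_\ell)\le C\rho+\varepsilon$.

Now $v_t(\sigma^1\cdot\sigma)\le|w_0\cdot\sigma|+v_t(X_\ell)$, and all these quantities are bounded. Since $\sigma^1$ and $\sigma$ are ordinary replicas, (27) gives $D_N(t)\le D_*(t)+C\rho+\varepsilon$.

Both functions are Lipschitz and nonincreasing, and $D_*(q_*)=0$. The bound therefore extends to all $t\in[0,1]$. Taking for $K$ a sufficiently small power of $N$ proves (22). ∎

We now combine this comparison with the cubic moment in (20). For a function $v$ of $|r|$, define the defect in the Ghirlanda–Guerra identities by
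$$\mathcal G_n(v)=\sup_{|F|\le1}\Big|\,nE\langle Fv(R_{1,n+1})\rangle-\sum_{b=2}^nE\langle Fv(R_{1b})\rangle-E\langle F\rangle\int v\,d\zeta_*\Big|.\tag{29}$$
Here $F$ ranges over functions of the overlaps of $n$ replicas. Let $r_1\le r_2\le r_3$ be the ordered values of $|R_{12}|,|R_{13}|,|R_{23}|$.

**Theorem 6.** For every $n\ge1$,
$$\|x_N-x_*\|_1+E\langle r_2-r_1\rangle+E\langle|T|-T\rangle+\frac1n\int_0^1\mathcal G_n(v_t)\,dt\le CN^{-c}.\tag{30}$$

To prove this, condition on $\sigma^1$. By symmetry, the expectations below do not depend on its value. Let $\Phi_F$ be the average of $F$ over $\sigma^2,\dots,\sigma^n$. Let $F^\flat(\tau)$ be the sum, over $2\le b\le n$, of the same average with $\sigma^b$ frozen at $\tau$. Then $\nabla\Phi_F={\rm Cov}_\omega(F^\flat,\nabla H)$.

By (10) with one replica, the square of this gradient in the metric $({\rm Hess}\,V)^{-1}$ is
$$\sup_B\Big\{2\,{\rm Cov}_\omega(F^\flat,\partial_BH)-{\rm Var}_\omega(\partial_BH)-\tfrac N2{\rm Tr}B^2\Big\}\le{\rm Var}_\omega F^\flat,$$
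where $B$ runs over symmetric matrices. The Brascamp–Lieb inequality [18] therefore says that
$$\mathcal B(F,F)=E\,{\rm Var}_\omega F^\flat-{\rm Var}\,\Phi_F$$
is a nonnegative quadratic form. Its value on $v_t(R_{12})$ is
$$\delta(t)=D_N(t)+M_N(t)^2-2E\langle v_t(R_{12})v_t(R_{13})\rangle\ge0.\tag{31}$$

Polarization gives
$$\mathcal B\big(v_t(R_{12}),F\big)=\sum_{b=2}^nE\langle Fv_t(R_{1b})\rangle-nE\langle Fv_t(R_{1,n+1})\rangle+M_N(t)E\langle F\rangle.$$
For $|F|\le1$ we have $\mathcal B(F,F)\le n^2$. By the Cauchy–Schwarz inequality,
$$\mathcal G_n(v_t)\le n\sqrt{\delta(t)}+\|x_N-x_*\|_1.\tag{32}$$

Average (18) over three replicas and insert (31). The result is
$$\frac32\int_0^1\delta(t)\,dt+\frac13E\langle(r_2-r_1)^3\rangle+E\langle|T|-T\rangle\le\mathcal F(\zeta_N)-E\langle T\rangle.\tag{33}$$

Put $\Delta=D_N-D_*$. From $D_\zeta'=-2M_\zeta$ and $M_\zeta'=x_\zeta-1$, an integration by parts gives
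$$\mathcal F(\zeta_N)-\mathcal F(\zeta_*)=\frac34\Delta(0)\big(M_N(0)+M_*(0)\big)+\frac34\int_0^1\Delta\,(x_N+x_*)\,dt.$$
By Theorem 5 and (20), the right side of (33) is thus at most $\varepsilon-\frac34\int\Delta_-x_*\,dt$, where $\Delta_-$ is the negative part. The terms on the left are nonnegative. Hence each of them, and also $\int\Delta_-x_*\,dt$, is at most $\varepsilon$.

Since $\Delta$ is Lipschitz and $x_*(t)\ge t/C$, we get $\sup|\Delta|\le\varepsilon$. Finally $\Delta''=2(x_*-x_N)$ has bounded variation. Comparing it with a second difference of step $\eta$ gives $\|x_N-x_*\|_1\le C(\eta+\varepsilon/\eta^2)$. We optimize in $\eta$ and use (32). ∎

The next statement is a quantitative version of the reconstruction of Baffioni and Rosati [19]. It holds for all $\beta>0$.

**Proposition 7.** For each $n\ge2$ there is a finitely supported measure $\hat\zeta$, with $\|x_{\hat\zeta}-x_*\|_1\le2/n$, whose cascade can be coupled with $n$ replicas as follows. Outside an event of probability $Cn^{1/c}N^{-c}$, there are signs $s_a$ such that
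$$|s_as_bR_{ab}-Q_{ab}|\le2/n\qquad(a<b\le n).\tag{34}$$

In the proof $n$ plays the part of $K$. First let $\beta\le1$. Then $P=\log2+\beta^2/4$, and $p_N$ is convex in $\beta$, with derivative $\frac\beta2(1-E\langle R_{12}^2\rangle)$. Bound this derivative below by a backward difference quotient of step $\beta N^{-1/4}$. Theorem 1(a) gives $E\langle R_{12}^2\rangle\le CN^{-1/4}$, so we may take $\hat\zeta=\delta_0$.

Now let $\beta>1$, and let $\chi_t$ be the indicator of $|r|>t$. It differs from $(v_t-v_{t+\eta})/\eta$ only when $t<|r|<t+\eta$. Theorem 6 gives
$$\int_0^1\mathcal G_l(\chi_t)\,dt\le Cl\,(\eta+N^{-c}/\eta),$$
which is at most $\varepsilon$ for $l\le n$ and a suitable $\eta$.

For $u\in[0,1)$ introduce the thresholds $t_i=(i+u)/n<1$, $i\ge1$. Round $|r|$ to the largest threshold strictly below it, or to $0$ if there is none. Let $\hat\zeta$ be the image of $\zeta_*$ under this rounding.

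A rounded triangle fails to be ultrametric only if some threshold lies in $[r_1,r_2)$. On average over $u$, this has probability at most $nE\langle r_2-r_1\rangle$. We can therefore fix $u$ so that $\sum_{l\le n}\sum_i\mathcal G_l(\chi_{t_i})\le\varepsilon$, and so that the rounded array is ultrametric except with probability $\varepsilon$.

We compare its law with that of the cascade, one label at a time. An ultrametric extension of an array on $l$ labels is determined by the largest new entry $q$ and a label $a$ attaining it. There are at most $l(n+1)$ such extensions. Among ultrametric extensions, the indicator of the given one is
$$\mathbf 1\{Q_{a,l+1}\ge q\}-\sum_b\mathbf 1\{Q_{b,l+1}>q\}.$$
Here $b$ runs over one representative of each cluster of overlap greater than $q$, inside the cluster of overlap at least $q$ that contains $a$.

For the cascade, the conditional mean of each term is given by (14). For the rounded overlaps the same formula holds, with an error whose modulus, summed over all old arrays, is at most the corresponding $\mathcal G_l(\chi_{t_i})$. This follows by taking for $F$ the sign of the error. Non-ultrametric extensions contribute a further $\varepsilon$. Each label therefore increases the total variation distance by at most $\varepsilon$. After $n$ steps, the two arrays can be coupled to agree except with probability $\varepsilon$.

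It remains to choose the signs. By Theorem 6, every triangle has product of overlaps at least $-n^{-3}$, except with probability $\varepsilon$. In each cluster of positive rounded overlap, choose a label $o$ and put $s_a={\rm sign}\,R_{oa}$. All overlaps within the cluster exceed $1/n$ in modulus, so there $s_as_bR_{ab}=|R_{ab}|$. Between different clusters, $Q_{ab}=0$ and $|R_{ab}|\le2/n$. This proves (34). ∎

We can now prove the main result.

**Theorem 8.** There is an absolute constant $c>0$ with the following property. For every $\beta>0$ and every even $C^2$ function $g$ with $g',g''$ bounded, there is a constant $C$ such that, for all $N\ge2$,
$$\big|E\log\omega(e^{g(z)})-f_g(x_*)\big|\le CN^{-c},\tag{35}$$
$$\Big|\phi_N-\frac{\beta^2}2\int_0^1q\,x_*(q)\,dq\Big|\le CN^{-c}.\tag{36}$$
In particular $|\psi_N-f(x_*)|\le CN^{-c}$, and the marginal free energy satisfies (7).

For an $n\times n$ covariance matrix $R$ with unit diagonal, put
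$$\Psi(R)=E\log\Big(\frac1n\sum_{a\le n}e^{g(z_a)}\Big),$$
where $(z_a)$ is centered Gaussian with covariance $R$. Since $g$ is even, $\Psi$ is unchanged by $R_{ab}\mapsto s_as_bR_{ab}$. Gaussian interpolation gives
$$|\Psi(R)-\Psi(R')|\le\tfrac12\|g'\|_\infty^2\max_{a\ne b}|R_{ab}-R'_{ab}|.\tag{37}$$

Let $G=\omega(e^{g(z)})$, and let $G_n$ be the empirical mean of $e^{g(z)}$ over $n$ replicas. Then $\|G_n-G\|_2\le Cn^{-1/2}$. By Jensen's inequality, $G^{-1}$ and $G_n^{-1}$ are bounded in $L^2$. Using $|\log G_n-\log G|\le|G_n-G|(G_n^{-1}+G^{-1})$, we obtain
$$|E\log G-E\langle\Psi(R)\rangle|\le Cn^{-1/2}.$$

The same argument applied to (15), with an independent $\xi$ for each sampled leaf, gives $|f_g(x_{\hat\zeta})-E\Psi(Q)|\le Cn^{-1/2}$. Here the diagonal of $Q$ is set equal to $1$. By Proposition 7, (37) and (8), the left side of (35) is at most
$$C\big(n^{-1/2}+n^{1/c}N^{-c}\big).$$
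Taking for $n$ a small power of $N$ proves (35).

For (36), note that $H(\sigma^1)$ is $\beta N/2$-Lipschitz and that $\kappa=1/(2N)+O(N^{-2})$. Jensen's inequality and (11) give
$$\kappa E\langle H\rangle\le\phi_N\le\log E\langle e^{\kappa H}\rangle\le\kappa E\langle H\rangle+C/N.$$
By (21), therefore, $\phi_N=\frac{\beta^2}4(1-E\langle R_{12}^2\rangle)+O(1/N)$. We have $E\langle R_{12}^2\rangle=D_*(0)+\varepsilon$, by (20) when $\beta>1$ and by the proof of Proposition 7 when $\beta\le1$. Since $1-D_*(0)=2\int_0^1q\,x_*\,dq$, this proves (36). Then (7) follows from (3). ∎

The order parameter in (35) does not depend on the final condition $g$. We turn to the consequence for the hypersurfaces of [1], which are level sets of the two functionals $f(x)$ and $\frac12\beta^2\int q\,x\,dq$.

**Proposition 9.** Each of the sets
$$\{x:\ f(x)=\psi_N\},\qquad\Big\{x:\ \tfrac12\beta^2\int_0^1q\,x(q)\,dq=\phi_N\Big\}$$
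contains a point at $L^1$ distance at most $CN^{-c}$ from $x_*$. The same holds with the Cesàro means of $\psi_N$ and $\phi_N$. In particular, the distance in Assumption 8 of [1] is $O(N^{-c})$.

To see this, move from $x_*$ along the segment towards $x\equiv0$ or towards $x\equiv1$. By (9), both functionals have a strictly negative initial derivative on the first segment. When $\beta>1$, both have a strictly positive one on the second. When $\beta\le1$ only the first segment is needed, since $\psi_N\le\beta^2/2$ and $\phi_N\le\beta^2/4$ [1, Theorem 2]. Theorem 8 and the intermediate value theorem give the claim for large $N$. For bounded $N$ it suffices that the sets are nonempty [1]. We may assume $c<1$, and then the Cesàro means obey the same estimates. ∎

Summing (7) also gives the Parisi formula in every window of sizes:
$$|E\log Z_{N+M}-E\log Z_N-MP|\le CM^{1-c},$$
uniformly in $N$.

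A power law is the correct form for (7). For $\beta>1$ and large $N$, it is shown in [8] that $P-p_N\ge N^{-11/12}/C$. Since $E\log Z_N=Np_N+\phi_N$ and $\phi_N$ is bounded, the exponent $c$ cannot exceed $11/12$.

The exponent produced by our proof is small, and we have not optimized it. Thus (7) controls each increment, but does not sharpen the rate of [8] for their mean. The constant depends on $\beta$, and the argument uses Gaussian couplings and zero field. The optimal exponent, and the corresponding estimate for ground state energies, are not settled here.
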